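\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\R{{\mathbb{R}}}
\def\N{{\mathcal{N}}}
\def\cC{{\mathcal{C}}}

\begin{document}

\title{Regularization and pseudorandom generators\\ for Gaussian polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a standard Gaussian vector in $\R^n$. We construct a random vector $V$, using $2^{O(d)}\log^4(1/\varepsilon)\log(n/\varepsilon)$ random bits and one uniform angle, such that for every polynomial $p$ of degree at most $d$ the laws of $p(V)$ and $p(G)$ are within $\varepsilon$ in total variation. Discretizing the angle gives an explicit pseudorandom generator, with the same seed length, for polynomial threshold functions of degree $d$ under the Gaussian measure. A seed of polylogarithmic length was known for $d\le 2$, while for $d\geq 3$ the best dependence on the error was $\varepsilon^{-o(1)}$. We follow the regularization method of Bally, Caramellino and Poly \cite{BCP}, in which total variation is reduced to a weak distance and non-degeneracy is checked for the Gaussian limit only. The new ingredient is an exponentially small bound on that weak distance. It is proved by induction on the degree and uses no structure theorem for polynomials.
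\end{abstract}

\tableofcontents

\section{Introduction}

A polynomial threshold function of degree $d$ is the indicator function of a set $\{p\geq0\}$, where $p$ is a real polynomial of degree at most $d$ on $\R^n$. Let $G$ be a standard Gaussian vector in $\R^n$. A \emph{pseudorandom generator} for these functions, with error $\varepsilon$ and seed length $s$, is a random vector $V$ which is a function of $s$ fair bits and satisfies
\begin{equation}\label{I1}
\big|\P(p(V)\geq0)-\P(p(G)\geq0)\big|\leq\varepsilon\qquad\text{whenever }\deg p\leq d.
\end{equation}
We call a random vector \emph{explicit} if its coordinates are rational and can be computed from the bits in time polynomial in $n$ and $s$. Random sampling shows that generators with $s=O(d\log n+\log(1/\varepsilon))$ exist. The search for explicit ones has been an active subject since the work of Meka and Zuckerman \cite{MZ}. Kane \cite{K1} obtained $s=2^{O(d)}\varepsilon^{-O(1)}\log n$, and the dependence on $d$ was later made polynomial, $s=(d/\varepsilon)^{O(1)}\log n$, see \cite{OST,KM}.

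The dependence on $\varepsilon$ is much less well understood. For $d=1$, nearly optimal generators are given in \cite{KoM,GKM}. For $d=2$, Kane \cite{K3} reached a seed length polylogarithmic in $n/\varepsilon$. For $d\geq3$ the best result known to us is that of \cite{K2}: for every $c>0$ one can take $s=C(d,c)\,\varepsilon^{-c}\log n$. The constant $C(d,c)$ comes from an iterated decomposition of polynomials into non-singular pieces, and it grows extremely fast as $c\to0$. It remained open whether a polylogarithmic seed can be achieved for any fixed $d\geq3$. We prove that it can, for all $d$, with an exponent that does not depend on $d$.

\medskip

Our starting point is the paper of Bally, Caramellino and Poly \cite{BCP}. There a localized integration by parts is used to pass from a weak distance between two random variables, such as the distance between their characteristic functions, to the total variation distance. Only the limit has to be non-degenerate, provided that the Malliavin matrices are also weakly close. (For related bounds in total variation on Gaussian spaces, see \cite{NP,KZ}.) This suits the present problem for two reasons. First, we have no a priori information on the non-degeneracy of $p(V)$. Second, the Malliavin derivative of a polynomial is again a polynomial, so one weak distance controls both the variable and its derivative. This distance is
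\begin{equation}\label{I2}
\Delta_d(Z)=\sup_{P}\frac{\big|\E e^{iP(Z)}-\E e^{iP(G)}\big|}{1+\|P\|},
\end{equation}
where $G$ is a standard Gaussian vector with the dimension of $Z$, the supremum runs over the real polynomials of degree at most $d$, and $\|P\|^2=\E P(G)^2$. Suppose that $Z=(Z',Z'')\in\R^{2n}$, that $\theta$ is an independent uniform angle, and that $V=Z'\cos\theta+Z''\sin\theta$. Integrating by parts in the single variable $\theta$, we prove (Proposition \ref{TV}) that
\begin{equation}\label{I3}
d_{TV}(p(V),p(G))\leq Cd\,\Delta_d(Z)^{1/(16d)}\qquad\text{whenever }\deg p\leq d.
\end{equation}

\medskip

The main work is then to make $\Delta_d(Z)$ exponentially small with few random bits. Let $X$ be a standard Gaussian vector, and let $Y$ be an independent random vector of which we know only that its moments of order up to $4K$ are Gaussian. We prove (see Theorem \ref{main} for a precise statement) that if $K\geq 2^{O(d)}k$ and $\delta\leq 2^{-O(d)}/K$, then
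\begin{equation}\label{I4}
\big|\E e^{ip(\delta Y+\sqrt{1-\delta^2}X)}-\E e^{ip(X)}\big|\leq e^{-k}
\qquad\text{whenever }\deg p\leq d,\ \|p\|\leq e^k.
\end{equation}
No constant depends on the dimension. A Taylor expansion of the exponential would require $\delta\|p\|\lesssim1$, whereas here $\|p\|$ may be exponentially larger than $1/\delta$.

Let us describe the argument. Put $F(y)=\E e^{ip(\delta y+\sqrt{1-\delta^2}X)}$. The function $|F|^2$ is an average of functions of the same type with phases of degree $d-1$, so it is controlled by induction. This is Weyl differencing. Over finite fields it is the basis of the generators of Bogdanov and Viola, Lovett, and Viola \cite{BV,L,V}, and we borrow from \cite{V} the distinction between phases of small and of large bias. In the case of large bias, however, that argument uses the translation invariance of the uniform measure, and a Gaussian measure in high dimension has no such property. We proceed differently. We multiply $e^{ip}$ by an extremal polynomial, chosen so that the smoothed function $u$ has no zeros with high probability. The induction controls $\bar u\,\partial_\delta u$, and we recover $u$ itself, including its argument, by integrating a differential equation in $\delta$.

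\medskip

Once (\ref{I4}) is known, we remove the Gaussian noise step by step with the geometric weights introduced by Kane \cite{K2,K3}. Together with (\ref{I3}) this gives $d_{TV}(p(V),p(G))\leq\varepsilon$ with
\begin{equation}\label{I5}
s\leq C^d\log^4(1/\varepsilon)\log(n/\varepsilon)
\end{equation}
random bits and one angle (Theorem \ref{TVseed}). Discretizing the angle gives an explicit generator with seed length (\ref{I5}) (Theorem \ref{PRG}). As a consequence, for fixed $d$ the Gaussian measure of $\{p\geq0\}$ can be computed deterministically to within $n^{-O(1)}$ in quasi-polynomial time. We also treat arbitrary functions of several threshold functions (Proposition \ref{several}).

The method has its limits. Each step of the induction costs a constant factor, so (\ref{I5}) is exponential in $d$, and the generators of \cite{OST,KM} remain better when $d$ is large compared with $\log(1/\varepsilon)$. We do not reach the optimal length $O(d\log n+\log(1/\varepsilon))$. Finally, the proof uses Gaussian noise in an essential way and says nothing about the discrete cube.

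\section{The framework}

We write $\gamma$ for the standard Gaussian measure, $\|\cdot\|_r$ for the norm of $L^r(\gamma)$, and $\|\cdot\|=\|\cdot\|_2$. The letters $G,X$ denote standard Gaussian vectors, independent of everything else. Functions and polynomials are complex valued unless we say that they are real. All the functions to which we apply the operators below are smooth, with derivatives of polynomial growth. The letter $C$ denotes an absolute constant, which may change from line to line. We use the following objects.

\begin{itemize}
\item[$\clubsuit$] The Hermite expansion $f=\sum_{j\geq0}f_j$, where $f_j$ is the projection of $f$ on the $j$-th Wiener chaos. It is a polynomial of degree at most $j$.

\item[$\clubsuit$] The Ornstein--Uhlenbeck operators and the number operator
\[
U_tf(y)=\E f\big(ty+\sqrt{1-t^2}X\big),\quad t\in[0,1],\qquad \N f(x)=\<x,\nabla f(x)\>-\sum_i\partial_i^2f(x).
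\]
One has $(U_tf)_j=t^jf_j$ and $(\N f)_j=jf_j$, and $t\,\partial_tU_tf(y)=U_t\N f(y)$ for every $y$ and every $t<1$.

\item[$\clubsuit$] \emph{Designs.} A random vector $Y$ is a design of order $r$ if $\E Q(Y)=\E Q(G)$ for every polynomial $Q$ of degree at most $r$. Independent designs of order $r$, put side by side, form a design of order $r$. Hence, when we compute the expectation of a polynomial of degree at most $r$ in independent designs, we may replace them by independent Gaussian vectors. In particular $\sum_j a_jY_j$ is a design if the $Y_j$ are independent designs and $\sum_j a_j^2=1$.
\end{itemize}

We rely on two classical inequalities.

\begin{itemize}
\item[$\blacklozenge$] \textbf{[Hypercontractivity]} (see \cite[Chapter 5]{J}) For $r\geq2$ and $t^2(r-1)\leq1$ one has $\|U_tf\|_r\leq\|f\|$. Therefore, for polynomials $Q,Q'$ of degrees at most $j,j'$,
\begin{equation}\label{hyp}
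\|Q\|_r\leq(r-1)^{j/2}\|Q\|,\qquad \|QQ'\|\leq3^{(j+j')/2}\|Q\|\,\|Q'\|.
\end{equation}

\item[$\blacklozenge$] \textbf{[Carbery--Wright]} (\cite[Theorem 8]{CW}) For a real polynomial $Q\neq0$ of degree at most $d$, where $d\geq1$, and for $a>0$,
\begin{equation}\label{CW}
\P\big(|Q(G)|\leq a\|Q\|\big)\leq Cd\,a^{1/d}.
\end{equation}
\end{itemize}

\subsection{Norms}

Fix an integer $K\geq1$ and a design $Y$ of order $4K$ in $\R^n$. We split $U_tf$ into a polynomial and a remainder:
\[
T_tf=\sum_{j=0}^Kt^jf_j,\qquad R_tf=U_tf-T_tf .
\]
Both are defined at every point, and $t\,\partial_tT_tf=T_t\N f$. Under the Gaussian measure the remainder is small: $\|R_tf\|\leq t^K\|f\|$. For $t\leq1/\sqrt3$ we can write $R_t=U_{1/\sqrt3}R_{\sqrt3t}$, and similarly for $T_t$ and $U_t$, so that
\begin{equation}\label{L4}
\|R_tf\|_4\leq(\sqrt3\,t)^K\|f\|,\qquad\|T_tf\|_4\leq\|f\|,\qquad\|U_tf\|_4\leq\|f\|.
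\end{equation}
Our aim is to show that $R_tf$ is also small at the random point $Y$, whose law may be singular, when $f$ belongs to the class
\[
\cC(d,k)=\big\{qe^{ip}:\ p\text{ real},\ \deg p\leq d,\ \deg q\leq k,\ \|p\|\leq e^k,\ \|q\|\leq e^k\big\}.
\]
Here $p$ and $q$ are polynomials, and $\|qe^{ip}\|=\|q\|$. We begin with some crude bounds.

\begin{lemma}\label{crude}
Let $f=qe^{ip}$ with $p$ real, and let $0\leq t\leq1/2$.

\textbf{A.} If $\deg q\leq2K$, then
\[
\E|U_tf(Y)|^2\leq\|q\|^2,\qquad\E|T_tf(Y)|^2=\|T_tf\|^2\leq\|q\|^2,\qquad\E|R_tf(Y)|^2\leq4\|q\|^2 .
\]

\textbf{B.} If $\deg q+\deg p\leq2K$, then
\[
\E|\partial_tU_tf(Y)|^2\leq2\|f\|\,\|\N f\|,\qquad\E|\partial_tT_tf(Y)|^2\leq\|f\|^2 .
\]
\end{lemma}

\textbf{Proof}. Put $\rho=\sqrt{1-t^2}$, $W=tY+\rho X$ and $W'=\rho Y-tX$. The pair $(W,W')$ is a design of order $4K$ in $\R^{2n}$. By Jensen's inequality, $\E|U_tf(Y)|^2\leq\E|q(W)|^2=\|q\|^2$. The other assertions of A follow because $|T_tf|^2$ is a polynomial of degree at most $2K$.

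For B, note that $\rho\,\partial_tU_tf(Y)=\E(\<\nabla f(W),W'\>\mid Y)$. The function $|\<\nabla f(x),x'\>|^2=|\<\nabla q(x)+iq(x)\nabla p(x),x'\>|^2$ is a polynomial of degree at most $4K$. Its Gaussian mean is $\int|\nabla f|^2d\gamma=\int\bar f\,\N f\,d\gamma$, which gives the first bound. The second holds because $\partial_tT_tf=\sum_{j\leq K}jt^{j-1}f_j$ and $jt^{j-1}\leq1$. $\square$

\section{Characteristic functions}

The following estimate is the core of the paper.

\begin{theorem}\label{main}
There is an absolute constant $A\geq400$ with the following property. Let $Y$ be a design of order $4K$ in $\R^n$, let $d\geq0$ be an integer, and suppose that
\[
\max(d,1)\leq k\leq A^{-d}K,\qquad0\leq t\leq\frac1{A^dK}.
\]
Then for every $f\in\cC(d,k)$,
\begin{equation}\label{mainest}
\E|R_tf(Y)|\leq e^{-k}.
\end{equation}
In particular $\big|\E U_tf(Y)-\int f\,d\gamma\big|\leq e^{-k}$.
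\end{theorem}

The last assertion follows from (\ref{mainest}) because $\E T_tf(Y)=\int f\,d\gamma$. With $f=e^{ip}$ it is (\ref{I4}). The polynomial factors $q$ are needed to close the induction. We first prove two lemmas.

\begin{lemma}\label{prod}
Let $d\geq1$, $1\leq\ell\leq k'/20$, $k'\leq K$ and $0\leq t\leq1/10$. Assume that
\begin{equation}\label{IH}
\E|R_sg(Y)|\leq e^{-k'}\qquad\text{for all }g\in\cC(d-1,k')\text{ and }0\leq s\leq\sqrt2\,t.
\end{equation}
Let $f=qe^{ip}$ and $f'=q'e^{ip}$ be two elements of $\cC(d,\ell)$ with the same phase $p$. Then
\begin{equation}\label{prodest}
\E\Big|U_tf(Y)\,\overline{U_tf'(Y)}-T_tf(Y)\,\overline{T_tf'(Y)}\Big|\leq7e^{7\ell-k'}.
\end{equation}
\end{lemma}

\textbf{Proof}. Put $\Pi=U_tf\,\overline{U_tf'}$ and $\rho=\sqrt{1-t^2}$. With two independent Gaussian vectors $X,X'$,
\[
\Pi(y)=\E\Big(f(ty+\rho X)\,\overline{f'(ty+\rho X')}\Big).
\]
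Let $\sigma^2=(1+t^2)/2$ and $s=t/\sigma\leq\sqrt2\,t$. The vectors $S=(X+X')/\sqrt2$ and $h=\rho(X-X')/2$ are independent, and the two arguments above are $\sigma(sy+\sqrt{1-s^2}S)\pm h$. Writing $\E_h$ for the expectation over $h$, we get
\[
\Pi=\E_h\,U_sg_h,\qquad g_h=q_he^{ip_h},
\]
where
\[
q_h(z)=q(\sigma z+h)\,\overline{q'(\sigma z-h)},\qquad p_h(z)=p(\sigma z+h)-p(\sigma z-h).
\]
For fixed $h$ we have $\deg p_h\leq d-1$ and $\deg q_h\leq2\ell\leq k'$. If $z$ is standard Gaussian and independent of $h$, then each of $\sigma z\pm h$ is standard Gaussian. So by (\ref{hyp}),
\[
\E_h\|q_h\|^2\leq\|q\|_4^2\|q'\|_4^2\leq9^\ell e^{4\ell}\leq e^{7\ell},\qquad\E_h\|p_h\|^2\leq4e^{2\ell}\leq e^{7\ell}.
\]
By Markov's inequality, $g_h\in\cC(d-1,k')$ outside an event of probability at most $2e^{7\ell-2k'}$.

Let $Q=\E_hT_sg_h$, a polynomial of degree at most $K$, so that $\Pi-Q=\E_hR_sg_h$. We use (\ref{IH}) when $g_h\in\cC(d-1,k')$, and Lemma \ref{crude} A with the Cauchy--Schwarz inequality otherwise. This gives
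\begin{equation}\label{p1}
\E|\Pi(Y)-Q(Y)|\leq e^{-k'}+2\big(e^{7\ell}\big)^{1/2}\big(2e^{7\ell-2k'}\big)^{1/2}\leq4e^{7\ell-k'}.
\end{equation}

It remains to compare the two polynomials $Q$ and $T_tf\,\overline{T_tf'}$, and this can be done under the Gaussian measure. We have $\|\Pi-Q\|\leq s^K\E_h\|q_h\|\leq e^{4\ell-K}$. By (\ref{L4}),
\[
\|\Pi-T_tf\,\overline{T_tf'}\|\leq\|R_tf\|_4\|U_tf'\|_4+\|T_tf\|_4\|R_tf'\|_4\leq2e^{2\ell-K}.
\]
The polynomial $Q-T_tf\,\overline{T_tf'}$ thus has norm at most $3e^{4\ell-K}$. Its degree is at most $2K$, so its second moment at $Y$ is the Gaussian one. Together with (\ref{p1}) this proves (\ref{prodest}). $\square$

\medskip

The second lemma is deterministic. It says that a path $u$ which stays away from zero can be recovered, in a stable way, from $\dot u\bar u$.

\begin{lemma}\label{ode}
Let $u,v:[0,t]\to\mathbb{C}$ be of class $C^1$, with $u(0)=v(0)=1$. Assume that
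\[
\int_0^t|\dot v|\,ds\leq\frac12\qquad\text{and}\qquad J:=\int_0^t|\dot u\bar u-\dot v\bar v|\,ds\leq\frac1{16}.
\]
Then $|u(t)|\geq1/3$ and $|u(t)-v(t)|\leq45J$.
\end{lemma}

\textbf{Proof}. On $[0,t]$ we have $1/2\leq|v|\leq3/2$. The derivative of $|u|^2-|v|^2$ is $2\,\mathrm{Re}(\dot u\bar u-\dot v\bar v)$, so $\big||u|^2-|v|^2\big|\leq2J\leq1/8$, and hence $|u|\geq1/3$. Moreover
\[
\frac{d}{ds}\Big(\frac uv\Big)=\frac{(\dot u\bar u-\dot v\bar v)\,v+(|v|^2-|u|^2)\,\dot v}{\bar u\,v^2}.
\]
Integrating, $|u(t)/v(t)-1|\leq12\,(\frac32J+J)=30J$. We multiply by $|v(t)|\leq3/2$. $\square$

\medskip

\textbf{Proof of Theorem \ref{main}}. We fix $Y$ and $K$ and argue by induction on $d$. If $d=0$, then $f$ is a polynomial of degree at most $K$ and $R_tf=0$.

Let $d\geq1$ and $f=qe^{ip}\in\cC(d,k)$, and put $k'=Ak$. Then $k'\leq A^{-(d-1)}K$ and $\sqrt2\,t\leq1/(A^{d-1}K)$, so (\ref{IH}) holds by induction. Lemma \ref{prod} is therefore available at every time in $[0,t]$. The conditions imposed on $A$ below are all absolute.

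Write $\psi=e^{ip}$, so that $\sum_m\|\psi_m\|^2=1$. We measure the bias of $\psi$ by
\[
\beta=\max_{m\geq0}e^{-m}\|\psi_m\|>0.
\]
For a polynomial $Q$ of degree at most $N$ we then have
\begin{equation}\label{bias}
\Big|\int Q\psi\,d\gamma\Big|\leq\|Q\|\sum_{m\leq N}\beta e^m\leq2\beta e^N\|Q\|.
\end{equation}
We will also use that, for any function $g$, the norm $\|g_j\|$ is the supremum of $|\int gH\,d\gamma|$ over the elements $H$ of the $j$-th chaos with $\|H\|=1$.

\smallskip

\textit{Step 1: small bias.} Suppose that $\beta\leq e^{-7k}$. By (\ref{bias}) with $Q=qH$ and by (\ref{hyp}),
\[
\|f_j\|\leq2\beta\,(e\sqrt3)^{k+j}e^k\leq2e^{-4k}\,5^j .
\]
Since $t\leq1/10$, this gives $\|T_tf\|\leq4e^{-4k}$. Lemma \ref{prod} with $f'=f$ and $\ell=k$ gives $\E|U_tf(Y)|^2\leq\|T_tf\|^2+7e^{7k-k'}$. Hence
\[
\E|R_tf(Y)|\leq8e^{-4k}+3e^{(7k-k')/2}\leq e^{-k}.
\]

\smallskip

\textit{Step 2: a reference function.} From now on $\beta>e^{-7k}$. Let $m$ attain the maximum in the definition of $\beta$. Then $m<7k\leq K$ and $\|\psi_m\|=\beta e^m>e^{-7k}$. We define
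\[
r=\frac{\overline{\psi_m}}{\|\psi_m\|^2},\qquad w=re^{ip}.
\]
Thus $\deg r\leq m$, $\|r\|=1/(\beta e^m)\leq e^{7k}$ and $w_0=\int w\,d\gamma=1$. Although $\|w\|$ may be exponentially large, the low order components of $w$ are not. Indeed, let $j\geq1$ and let $H$ be in the $j$-th chaos with $\|H\|=1$. By H\"older's inequality and (\ref{hyp}),
\[
\|rH\|\leq\|r\|_{2+2/K}\|H\|_{2K+2}\leq(1+2/K)^{m/2}(2K+1)^{j/2}\|r\|\leq e\,(3K)^{j/2}\|r\|.
\]
Now (\ref{bias}) with $Q=rH$ and $N=m+j$ gives
\begin{equation}\label{wj}
\|w_j\|\leq2e^{j+1}(3K)^{j/2}\leq(26\sqrt K)^j,\qquad j\geq1.
\end{equation}

For $1\leq j\leq K$ let $\nu=2\lceil K/j\rceil$. Then $\nu$ is even, $\nu\leq2K$ and $2K\leq j\nu\leq4K$. So $|w_j|^\nu$ is a polynomial of degree at most $4K$, and by (\ref{hyp}) and (\ref{wj}),
\[
\E|w_j(Y)|^\nu=\|w_j\|_\nu^\nu\leq(37K)^{j\nu}.
\]
Since $Kt\leq1/400$, Markov's inequality gives
\[
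\P\big(t^j|w_j(Y)|>3^{-j}\big)\leq(111Kt)^{j\nu}\leq e^{-2K}.
\]
Consequently the event
\[
\Omega_1=\Big\{\sum_{j=1}^Kt^j|w_j(Y)|\leq\frac12\Big\}
\]
has probability at least $1-Ke^{-2K}\geq1-e^{-K}$.

\smallskip

\textit{Step 3: recovering the reference function.} For $0\leq s\leq t$ set
\[
u(s)=U_sw(Y),\qquad v(s)=T_sw(Y).
\]
Then $u(0)=v(0)=1$, and $\int_0^t|\dot v|\,ds\leq1/2$ on $\Omega_1$. The function $\N w$ has the same phase as $w$:
\[
\N w=\Big(\N r+ir\,\N p-2i\sum_l\partial_lr\,\partial_lp+r|\nabla p|^2\Big)e^{ip}.
\]
The polynomial in brackets has degree at most $7k+2d\leq9k$. To bound its norm, we use the identity $2\sum_l\partial_lQ\,\partial_lQ'=Q\,\N Q'+Q'\,\N Q-\N(QQ')$, the inequality $\|\N Q\|\leq(\deg Q)\|Q\|$, and (\ref{hyp}). These give the bound $e^{Ck}$. So there is an absolute constant $a\geq9$, not depending on $A$, such that
\[
f,\ w,\ \N w\in\cC(d,\ell),\qquad\ell=ak.
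\]
We require $A\geq20a$. Since $s\dot u(s)=U_s\N w(Y)$ and $s\dot v(s)=T_s\N w(Y)$, Lemma \ref{prod} applied to the pair $(\N w,w)$ gives
\[
\E|\dot u\bar u-\dot v\bar v|(s)\leq\frac7s\,e^{7\ell-k'},\qquad0<s\leq t.
\]
Lemma \ref{crude} bounds the same quantity by $3e^{2\ell}$. We use this second bound for $s\leq e^{-k'}$ and the first one for larger $s$. With $J$ as in Lemma \ref{ode}, we obtain
\begin{equation}\label{EJ}
\E J\leq3e^{2\ell-k'}+7k'e^{7\ell-k'}\leq10\,e^{7\ell-k'/2}.
\end{equation}
Let $\Omega=\Omega_1\cap\{J\leq1/16\}$. Then
\begin{equation}\label{Omega}
\P(\Omega^c)\leq e^{-K}+16\,\E J\leq161\,e^{7\ell-k'/2},
\end{equation}
and on $\Omega$, by Lemma \ref{ode}, $|u(t)|\geq1/3$ and $|u(t)-v(t)|\leq45J$.

\smallskip

\textit{Step 4: division.} We have the identity
\[
R_tf(Y)\,\overline{u(t)}=\Big(U_tf(Y)\,\overline{u(t)}-T_tf(Y)\,\overline{v(t)}\Big)+T_tf(Y)\,\overline{\big(v(t)-u(t)\big)}.
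\]
The first term on the right is bounded by Lemma \ref{prod}, applied to the pair $(f,w)$. For the second we use Lemma \ref{crude} A and the fact that $J^2\leq J$ on $\Omega$. Therefore
\[
\E\big(|R_tf(Y)|1_\Omega\big)\leq21\,e^{7\ell-k'}+135\,e^k(\E J)^{1/2}.
\]
Also $\E(|R_tf(Y)|1_{\Omega^c})\leq2e^k\,\P(\Omega^c)^{1/2}$, again by Lemma \ref{crude} A. With (\ref{EJ}) and (\ref{Omega}) we conclude that
\[
\E|R_tf(Y)|\leq Ce^{5\ell-k'/4}=Ce^{(5a-A/4)k}.
\]
Since $k\geq1$, this is at most $e^{-k}$ if the absolute constant $A$ is large enough. $\square$

\begin{remark}
Compare with \cite{K2}, where the polynomial is first approximated by a function of polynomials whose joint gradients are non-degenerate to high order. Each new piece can make the earlier ones degenerate, and this is the source of the very large constants there. Here $p$ is never decomposed. The only object attached to it is the polynomial $r$, of degree $O(k)$, and passing from degree $d$ to degree $d-1$ only replaces $k$ by $Ak$.
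\end{remark}

\subsection{Removing the Gaussian noise}

Let $d\geq1$ and $k\geq d$, and put
\begin{equation}\label{param}
K=\lceil A^dk\rceil,\qquad\delta=\frac1{A^dK},\qquad\rho=\sqrt{1-\delta^2},\qquad L=\lceil2k/\delta^2\rceil .
\end{equation}
Notice that $L\leq C^dk^3$. Given independent designs $Y_0,\dots,Y_L$ of order $4K$, we consider, as in \cite{K2,K3}, a sum with geometric weights:
\begin{equation}\label{Z}
Z=\delta\sum_{j=0}^{L-1}\rho^jY_j+\rho^LY_L .
\end{equation}
The squares of the weights add up to one.

\begin{proposition}\label{hybrid}
The vector (\ref{Z}) satisfies $\Delta_d(Z)\leq4Le^{-k}$.
\end{proposition}

\textbf{Proof}. Let $P$ be a real polynomial of degree at most $d$. For $0\leq j\leq L$ set
\[
S_j=\delta\sum_{l<j}\rho^lY_l,\qquad W_j=S_j+\rho^jX,\qquad P^{(j)}(x)=P(S_j+\rho^jx).
\]
Then $W_0=X$ and each $W_j$ is a design, so $\E\|P^{(j)}\|^2=\E P(W_j)^2=\|P\|^2$. For $j<L$ we have
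\[
P(W_j)=P^{(j)}(X),\qquad P(W_{j+1})=P^{(j)}(\delta Y_j+\rho X).
\]
We condition on $S_j$ and apply Theorem \ref{main} to $e^{iP^{(j)}}$ on the event $\{\|P^{(j)}\|\leq e^k\}$. The complementary event has probability at most $e^{-k}\|P\|$. Thus
\[
\big|\E e^{iP(W_{j+1})}-\E e^{iP(W_j)}\big|\leq e^{-k}(1+2\|P\|).
\]
It remains to compare $W_L$ with $Z$. The moments of the pair $(W_L,Z)$ of order up to $2d$ are those of two standard Gaussian vectors with correlation $1-\rho^{2L}$. Moreover $\rho^{2L}\leq e^{-2k}$. Hence, in terms of the Hermite components of $P$,
\[
\E\big(P(W_L)-P(Z)\big)^2=2\sum_{j\leq d}\big(1-(1-\rho^{2L})^j\big)\|P_j\|^2\leq2d\,e^{-2k}\|P\|^2 .
\]
Adding up, $\Delta_d(Z)\leq(2L+\sqrt{2d})e^{-k}\leq4Le^{-k}$. $\square$

\medskip

We now produce such a vector from finitely many bits, by the usual construction of variables with limited independence.

\begin{corollary}\label{seed}
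Let $n,d\geq1$ and $0<\eta\leq1/2$. There is an explicit random vector $\widehat Z$ in $\R^n$, which is a function of at most $C^d\log^4(1/\eta)\log(n/\eta)$ fair bits, such that $\Delta_d(\widehat Z)\leq\eta$.
\end{corollary}

\textbf{Proof}. Take $k=\lceil C(d+\log(1/\eta))\rceil$, with $C$ so large that $4Le^{-k}\leq\eta/2$ in (\ref{param}). Let $b$ be an even integer with $2^b\geq n$, to be chosen below. For each $j\in\{0,\dots,L\}$, independently, draw a uniform polynomial of degree less than $4K$ over the field with $2^b$ elements, and evaluate it at $n$ distinct points. We read the values as integers $a_{j,1},\dots,a_{j,n}\in\{0,\dots,2^b-1\}$. They are uniform, and any $4K$ of them are independent. This uses $4K(L+1)b$ bits.

Let $\Phi$ be the standard normal distribution function, and let $\xi_{j,l}$ be independent uniform variables on $(0,1)$, which serve only in the analysis. Define
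\[
Y_{j,l}=\Phi^{-1}\big(2^{-b}(a_{j,l}+\xi_{j,l})\big),\qquad\widehat Y_{j,l}=\Phi^{-1}\big(2^{-b}(a_{j,l}+\tfrac12)\big).
\]
The coordinates of $Y_j$ are standard Gaussian and any $4K$ of them are independent, so $Y_j$ is a design of order $4K$. Let $Z$ be given by (\ref{Z}). Let $\widehat Z$ be the same combination of the $\widehat Y_j$, with each coordinate computed as a dyadic rational up to an error $2^{-b}$. This vector is explicit.

Outside an event of probability at most $2n(L+1)2^{-b/2}$, all the arguments of $\Phi^{-1}$ above lie in $[2^{-b/2},1-2^{-b/2}]$. On this interval $|\Phi^{-1}|\leq\sqrt b$ and $(\Phi^{-1})'\leq C2^{b/2}$. In that case $Z$ and $\widehat Z$ belong to $[-B,B]^n$ with $B=CL\sqrt b$, and $|Z-\widehat Z|_\infty\leq CL2^{-b/2}$.

A polynomial $P$ of degree at most $d$ is a combination of at most $(n+1)^d$ orthonormal Hermite polynomials, with coefficients bounded by $\|P\|$. So its Lipschitz constant on $[-B,B]^n$, for the norm $|\cdot|_\infty$, is at most $(CnB)^d\|P\|$. It follows that
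\[
\Delta_d(\widehat Z)\leq\Delta_d(Z)+4n(L+1)2^{-b/2}+(CnL\sqrt b)^d\,L\,2^{-b/2}.
\]
This is at most $\eta$ for some $b\leq Cd\log(dnL/\eta)$. Since $KL\leq C^dk^4$, the number of bits is as stated. $\square$

\section{Regularization lemma}

Throughout this section $d\geq1$, $Z=(Z',Z'')$ is an arbitrary random vector in $\R^n\times\R^n$, and $\theta$ is uniform on $[0,2\pi)$ and independent of $Z$. For a real polynomial $p$ of degree at most $d$ we set
\begin{equation}\label{V}
V=Z'\cos\theta+Z''\sin\theta,\qquad F=p(V),\qquad DF=\partial_\theta F .
\end{equation}
This is a Malliavin calculus with a single variable, and the Malliavin matrix of $F$ is the scalar $(DF)^2$. For fixed $Z$, the variable $F$ is a trigonometric polynomial in $\theta$ of degree at most $d$. The use of such a rotation, together with a count of the zeros of the trigonometric polynomial, comes from \cite{K0}. When $Z$ is replaced by a standard Gaussian vector of $\R^{2n}$ we write $F^G$ instead of $F$. The law of $F^G$ is that of $p(G)$.

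We smooth with the probability density
\[
\phi(x)=c\Big(\frac{\sin(x/4)}{x/4}\Big)^4 .
\]
It has a finite first moment, and its Fourier transform $\widehat\phi$ is bounded by one and vanishes outside $[-1,1]$. For $\lambda>0$ put $\phi_\lambda(x)=\lambda^{-1}\phi(x/\lambda)$ and $f_\lambda=f*\phi_\lambda$.

The next statement is the first order case of the regularization lemma of \cite{BCP}. In our setting the Sobolev norms which appear there can be replaced by the degree.

\begin{lemma}\label{RL}
For every Borel function $f$ with $|f|\leq1$ and all $\kappa,\lambda>0$,
\begin{equation}\label{RLest}
\big|\E f(F)-\E f_\lambda(F)\big|\leq2\,\P(|DF|\leq\kappa)+Cd\,\frac\lambda\kappa .
\end{equation}
\end{lemma}

\textbf{Proof}. Fix a smooth function $\Psi:\R\to[0,1]$ which vanishes on $[-1/2,1/2]$ and equals one outside $(-1,1)$. Let $\chi(x)=\Psi(x/\kappa)/x$, so that $\int|\chi'|\leq C/\kappa$. For $g\in C^1_b(\R)$, an integration by parts in $\theta$ gives
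\[
\E\big(g'(F)\Psi(DF/\kappa)\big)=\E\big(\partial_\theta(g(F))\,\chi(DF)\big)=-\E\big(g(F)\,\partial_\theta(\chi(DF))\big).
\]
For fixed $Z$, either $DF$ is constant in $\theta$ or it takes each value at most $2d$ times. In both cases $\int_0^{2\pi}|\partial_\theta(\chi(DF))|\,d\theta\leq2d\int|\chi'|$. So the left hand side is bounded by $Cd\|g\|_\infty/\kappa$. Applying this to the translates of $g$ and integrating, we get
\[
\big|\E\big((g(F)-g(F-z))\Psi(DF/\kappa)\big)\big|\leq Cd\,\|g\|_\infty\frac{|z|}\kappa,\qquad z\in\R .
\]
This is a bound on the total variation of a finite signed measure, so it extends to every bounded Borel function $g$. We take $g=f$ and integrate against $\phi_\lambda(z)\,dz$. The remaining part, with weight $1-\Psi(DF/\kappa)$, is at most $2\,\P(|DF|\leq\kappa)$. $\square$

\medskip

To use (\ref{RLest}) we need to know that $DF$ is rarely small. As in \cite{BCP}, we check this for the Gaussian limit and transfer it through the weak distance.

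\begin{lemma}\label{ND}
Suppose that $p(G)$ has variance one. Then for $0<\kappa\leq1$,
\[
\P(|DF|\leq\kappa)\leq Cd\,\kappa^{1/(2d)}+\frac{C\sqrt d}\kappa\,\Delta_d(Z).
\]
\end{lemma}

\textbf{Proof}. Fix $\theta$. Then $DF=Q(Z)$, where
\[
Q(z',z'')=\<\nabla p(z'\cos\theta+z''\sin\theta),\,-z'\sin\theta+z''\cos\theta\>
\]
is a real polynomial of degree at most $d$ on $\R^{2n}$. Its Gaussian norm satisfies $\|Q\|^2=\int|\nabla p|^2d\gamma=\sum_jj\|p_j\|^2\in[1,d]$. We have $1_{[-1,1]}\leq C\phi$, and $\phi(x)=\frac1{2\pi}\int_{-1}^1\widehat\phi(\xi)e^{i\xi x}d\xi$. So, by the definition (\ref{I2}) of $\Delta_d$,
\[
\P(|Q(Z)|\leq\kappa)\leq C\,\E\phi(Q(Z)/\kappa)\leq C\,\E\phi(Q(G)/\kappa)+C\Big(1+\frac{\sqrt d}\kappa\Big)\Delta_d(Z).
\]
Since $\phi(x)\leq C\min(1,x^{-4})$, inequality (\ref{CW}) gives
\[
\E\phi(Q(G)/\kappa)\leq C\,\P(|Q(G)|\leq\sqrt\kappa)+C\kappa^2\leq Cd\,\kappa^{1/(2d)}.
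\]
We conclude by integrating in $\theta$. $\square$

\subsection{The total variation distance}

We write $d_{TV}(F,F')=\sup_B|\P(F\in B)-\P(F'\in B)|$, where $B$ runs over the Borel sets. The absolute value may be dropped, since $B$ can be replaced by its complement.

\begin{proposition}\label{TV}
Let $V$ be given by (\ref{V}). For every real polynomial $p$ of degree at most $d$,
\[
d_{TV}(p(V),p(G))\leq Cd\,\Delta_d(Z)^{1/(16d)} .
\]
\end{proposition}

\textbf{Proof}. There is nothing to prove if $p$ is constant or if $\Delta_d(Z)\geq1$. So we may assume that $p(G)$ is centered with variance one, and we take any $\eta$ with $\Delta_d(Z)<\eta<1$. Let $B$ be a Borel set, let $R>0$, and put $f=1_{B\cap[-R,R]}$. By Chebyshev's inequality,
\[
\P(F^G\in B)-\P(F\in B)\leq R^{-2}+\E f(F^G)-\E f(F).
\]
For $\lambda\leq1$ we have
\[
f_\lambda(x)=\frac1{2\pi}\int_{-1/\lambda}^{1/\lambda}\widehat f(\xi)\,\widehat\phi(\lambda\xi)\,e^{i\xi x}d\xi,\qquad|\widehat f|\leq2R .
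\]
For fixed $\theta$, the variable $F$ is a polynomial in $Z$ of degree at most $d$ and of Gaussian norm one. Hence $|\E f_\lambda(F^G)-\E f_\lambda(F)|\leq CR\eta/\lambda^2$. We now apply Lemmas \ref{RL} and \ref{ND} to $F$ and to $F^G$, and obtain
\[
d_{TV}(F,F^G)\leq C\Big(\frac1{R^2}+\frac{R\eta}{\lambda^2}+d\,\frac\lambda\kappa+d\,\kappa^{1/(2d)}+\frac{\sqrt d\,\eta}\kappa\Big).
\]
It suffices to choose $\kappa=\eta^{1/8}$, $\lambda=\eta^{1/4}$ and $R=\eta^{-1/4}$, and to let $\eta$ decrease to $\Delta_d(Z)$. $\square$

\begin{theorem}\label{TVseed}
Let $n,d\geq1$ and $0<\varepsilon\leq1/2$. There is an explicit random vector $Z=(Z',Z'')$ in $\R^{2n}$, which is a function of at most $C^d\log^4(1/\varepsilon)\log(n/\varepsilon)$ fair bits, such that $V=Z'\cos\theta+Z''\sin\theta$ satisfies
\[
d_{TV}(p(V),p(G))\leq\varepsilon
\]
for every real polynomial $p$ of degree at most $d$ on $\R^n$.
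\end{theorem}

\textbf{Proof}. Apply Corollary \ref{seed} in dimension $2n$ with $\eta=(\varepsilon/(Cd))^{16d}$, and then Proposition \ref{TV}. The powers of $d$ which come from $\log(1/\eta)$ are absorbed in the factor $C^d$. $\square$

\begin{remark}
The law of $V$ is carried by finitely many ellipses. Some continuous randomness is necessary in Theorem \ref{TVseed}, since the total variation distance between a discrete law and an absolutely continuous one is equal to one. If one is interested only in half-lines, the angle can be dispensed with, by using Esseen's smoothing inequality and (\ref{CW}) in place of Proposition \ref{TV}. The integration by parts is what gives all Borel sets at once.
\end{remark}

\section{Applications}

\subsection{Polynomial threshold functions}

Let $M$ be a power of two. In each interval $[2\pi j/M,2\pi(j+1)/M)$, $0\leq j<M$, we choose an angle $\theta_j$ whose sine and cosine are rationals with $O(\log M)$ digits; the rational parametrization of the circle provides such angles. Let $\widehat\theta$ be uniform on $\{\theta_0,\dots,\theta_{M-1}\}$ and independent of $Z$, and set
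\[
\widehat V=Z'\cos\widehat\theta+Z''\sin\widehat\theta .
\]
This requires $\log_2M$ additional bits.

\begin{lemma}\label{angle}
Let $p_1,\dots,p_m$ be real polynomials of degree at most $d$. The total variation distance between the sign vectors $(\mathrm{sign}\,p_l(V))_{l\leq m}$ and $(\mathrm{sign}\,p_l(\widehat V))_{l\leq m}$ is at most $2dm/M$.
\end{lemma}

\textbf{Proof}. Fix $Z$, and couple the two angles by letting $\widehat\theta=\theta_j$ when $\theta$ falls in the $j$-th interval. Each function $\theta\mapsto p_l(V)$ either vanishes identically or has at most $2d$ zeros. So the sign vector is constant on all but at most $2dm$ of the $M$ intervals. $\square$

\begin{theorem}\label{PRG}
For all $n,d\geq1$ and $0<\varepsilon\leq1/2$ there is an explicit pseudorandom generator with error $\varepsilon$ for the polynomial threshold functions of degree $d$ under the standard Gaussian measure on $\R^n$, with seed length at most
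\[
C^d\log^4(1/\varepsilon)\log(n/\varepsilon).
\]
\end{theorem}

\textbf{Proof}. Take $Z$ from Theorem \ref{TVseed} with $\varepsilon/2$ in place of $\varepsilon$, and let $M$ be the smallest power of two exceeding $4d/\varepsilon$. By Lemma \ref{angle} with $m=1$, the vector $\widehat V$ satisfies (\ref{I1}). $\square$

\medskip

Running through all the seeds gives the following algorithm, which uses $p$ only through its signs at a list of points fixed in advance.

\begin{corollary}
Given a polynomial $p$ of degree $d$ on $\R^n$ with rational coefficients, one can compute $\P(p(G)\geq0)$ to within $\varepsilon$, deterministically, in time $\exp\big(C^d\log^4(1/\varepsilon)\log(n/\varepsilon)\big)$ times a polynomial in the size of the input.
\end{corollary}

\begin{remark}
For fixed $d\geq3$ and $\varepsilon=1/n$, the generator of \cite{K2} leads to time $\exp(n^{o(1)})$, against $\exp(O(\log^5n))$ here. The algorithm of De and Servedio \cite{DS} runs in time polynomial in $n^d$ for fixed $\varepsilon$, and so it is better in that regime. Its dependence on $\varepsilon$ comes from an iterated decomposition of the polynomial and gives no quasi-polynomial bound when $\varepsilon=1/n$.
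\end{remark}

\subsection{Functions of several threshold functions}

The distance $\Delta_d$ controls the joint characteristic function of any family of polynomials of degree $d$. So the same construction handles intersections of sets $\{p_l\geq0\}$, and more generally any function of their indicators. No assumption on the joint law of the polynomials is needed.

\begin{proposition}\label{several}
Let $n,d,m\geq1$ and $0<\varepsilon\leq1/2$, and put $\ell=m\log(2m/\varepsilon)$. There is an explicit random vector $\widehat V$ in $\R^n$, which is a function of at most $C^d\ell^4(\ell+\log n)$ fair bits, such that
\[
d_{TV}\Big(\big(\mathrm{sign}\,p_l(\widehat V)\big)_{l\leq m},\ \big(\mathrm{sign}\,p_l(G)\big)_{l\leq m}\Big)\leq\varepsilon
\]
for all real polynomials $p_1,\dots,p_m$ of degree at most $d$.
\end{proposition}

\textbf{Proof}. We may discard the zero polynomials and assume that $\|p_l\|=1$. Let $0<\kappa\leq1/2$, $\lambda=\kappa^2$ and $\eta=\kappa^{20m}$. Take $Z$ in $\R^{2n}$ with $\Delta_d(Z)\leq\eta$, as given by Corollary \ref{seed}, and put $F=(p_l(V))_{l\leq m}$ and $F^G=(p_l(G))_{l\leq m}$. Let $h:\R^m\to[0,1]$ depend only on the signs of the coordinates. Let $f=h\,1_{[-2/\kappa,2/\kappa]^m}$, and let $f_\lambda$ be the convolution of $f$ with $\phi_\lambda^{\otimes m}$.

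Consider the set $E=\{x:\ \kappa\leq|x_l|\leq1/\kappa\text{ for all }l\}$. If $x\in E$ and $|z|_\infty<\kappa$, then $f(x-z)=h(x)$. Hence $|h-f_\lambda|\leq Cm\lambda/\kappa=Cm\kappa$ on $E$, while $|h-f_\lambda|\leq1$ everywhere. By (\ref{CW}) and Chebyshev's inequality, $\P(F^G\notin E)\leq Cmd\,\kappa^{1/d}$. Proposition \ref{TV}, applied to each coordinate, gives the same bound for $\P(F\notin E)$, because $\eta^{1/(16d)}\leq\kappa^{1/d}$.

The Fourier transform of $f_\lambda$ is bounded by $(4/\kappa)^m$ and is supported in $[-1/\lambda,1/\lambda]^m$. For $\xi$ in this cube, $\|\sum_l\xi_lp_l\|\leq m/\lambda$. Conditioning on $\theta$, we get
\[
|\E f_\lambda(F)-\E f_\lambda(F^G)|\leq\Big(\frac4{\pi\kappa\lambda}\Big)^m\Big(1+\frac m\lambda\Big)\eta\leq\kappa .
\]
Altogether $|\E h(F)-\E h(F^G)|\leq Cmd\,\kappa^{1/d}$. This is at most $\varepsilon/2$ for $\kappa=(\varepsilon/(2Cmd))^d$, and then $\log(1/\eta)\leq Cd^2\ell$. We finish by applying Lemma \ref{angle}, with $M$ the smallest power of two exceeding $4dm/\varepsilon$. $\square$

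\medskip

For this class Yao and Zhao \cite{YZ} obtained a seed of length $\mathrm{poly}(m,d,1/\varepsilon)\log n$. For fixed $d$, Proposition \ref{several} keeps the polynomial dependence on $m$ and replaces $1/\varepsilon$ by $\log(1/\varepsilon)$.

\begin{thebibliography}{GKM}

\bibitem[BCP]{BCP} V. Bally, L. Caramellino, G. Poly. Regularization lemmas and convergence in total variation. \emph{Electron. J. Probab.} 25 (2020).

\bibitem[BV]{BV} A. Bogdanov, E. Viola. Pseudorandom bits for polynomials. \emph{SIAM J. Comput.} 39 (2010), 2464--2486.

\bibitem[CW]{CW} A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8 (2001), 233--248.

\bibitem[DS]{DS} A. De, R. A. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. \emph{Proc. STOC} (2014).

\bibitem[GKM]{GKM} P. Gopalan, D. M. Kane, R. Meka. Pseudorandomness via the discrete Fourier transform. \emph{SIAM J. Comput.} 47 (2018).

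\bibitem[J]{J} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[K1]{K0} D. M. Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. \emph{Comput. Complexity} 20 (2011).

\bibitem[K2]{K1} D. M. Kane. A small PRG for polynomial threshold functions of Gaussians. \emph{Proc. FOCS} (2011).

\bibitem[K3]{K2} D. M. Kane. A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length. \emph{Proc. CCC} (2014).

\bibitem[K4]{K3} D. M. Kane. A polylogarithmic PRG for degree 2 threshold functions in the Gaussian setting. \emph{Proc. CCC} (2015).

\bibitem[KM]{KM} Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. \emph{Proc. CCC} (2022).

\bibitem[KoM]{KoM} P. Kothari, R. Meka. Almost optimal pseudorandom generators for spherical caps. \emph{Proc. STOC} (2015).

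\bibitem[KZ]{KZ} E. Kosov, A. Zhukova. Estimates of the total variation distance between laws of Sobolev mappings on Gaussian spaces. arXiv:2607.25645 (2026).

\bibitem[L]{L} S. Lovett. Unconditional pseudorandom generators for low degree polynomials. \emph{Theory Comput.} 5 (2009), 69--82.

\bibitem[MZ]{MZ} R. Meka, D. Zuckerman. Pseudorandom generators for polynomial threshold functions. \emph{SIAM J. Comput.} 42 (2013), 1275--1301.

\bibitem[NP]{NP} I. Nourdin, G. Poly. Convergence in total variation on Wiener chaos. \emph{Stochastic Process. Appl.} 123 (2013), 651--674.

\bibitem[OST]{OST} R. O'Donnell, R. A. Servedio, L.-Y. Tan. Fooling Gaussian PTFs via local hyperconcentration. \emph{Proc. STOC} (2020). Full version with an appendix by D. M. Kane.

\bibitem[V]{V} E. Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Comput. Complexity} 18 (2009), 209--217.

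\bibitem[YZ]{YZ} P. Yao, M. Zhao. A pseudorandom generator for functions of low-degree polynomial threshold functions. \emph{Proc. ICALP} (2025).

\end{thebibliography}

\end{document}
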